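# RATIONAL INVARIANT FIELDS OF PROJECTIVE SYMPLECTIC AND ORTHOGONAL GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n$ be an integer not divisible by 16. We show that, for large $n$, every complex representation of $PSp_n$ has a rational field of invariants, with at most four exceptions up to trivial summands. For both $PSp_n$ and $PO_n$ we prove rationality for all representations whose degree exceeds an absolute constant. Along the way we obtain rationality for pairs of matrices over any infinite field of characteristic not 2. When 16 divides $n$, the same arguments show that these fields are rational over one field, which depends only on the type of the group and the 2-part of $n$.

## Introduction

Let $F$ be an infinite field of characteristic not 2. Give $E=F^n$ the standard symplectic form or the sum of squares, and let $\tilde G$ be its isometry group. The algebraic group $G=G_n=\tilde G/\mu_2$ is $PSp_n$ or $PO_n$. We always write $n=hm$, with $h$ a power of 2 and $m$ odd. Set $V=M_n(F)\oplus M_n(F)$, with $G$ acting by conjugation.

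Saltman [S] proved that $F(V)^G$ is rational for $h\le2$ and stably rational for $h=4$. Saltman and Tignol [ST] proved retract rationality for $h=8$. Beneish [Be] later studied these fields by lattice methods. For other generically free representations, the Corollary in [S] gives stable rationality if $h\le4$ and retract rationality if $h=8$, when $F$ is algebraically closed of characteristic 0. We replace these weaker properties by rationality, for $V$ and for nearly every other representation.

In characteristic 0, let $[\lambda]$ be the module of traceless tensors of symmetry type $\lambda$, where the partition $\lambda$ has at most $n/2$ rows. Every irreducible representation of $G$ is some $[\lambda]$, possibly twisted by the determinant in the orthogonal case. We call $|\lambda|$ its **degree**. For $PSp_n$ the degree is even, and $[2]$, $[1,1]$, $[1^4]$ are $S^2E$ and the primitive parts of $\bigwedge^2E$ and $\bigwedge^4E$.

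**Theorem.** *There are absolute constants $n_0$ and $C$ such that the following hold whenever $16\nmid n$. In b) and c), $F$ is algebraically closed of characteristic 0.*

*a) $F(V)^{PSp_n}$ and $F(V)^{PO_n}$ are rational over $F$.*

*b) If $n\ge n_0$, then $F(W)^{PSp_n}$ is rational for every representation $W$, except possibly when $W$ is, up to trivial summands, one of*
$$[1^4],\qquad [2]\oplus[2],\qquad [2]\oplus[1,1],\qquad [1,1]\oplus[1,1].\tag{$*$}$$
*For these four the field is stably rational.*

*c) Let $G$ be $PSp_n$, or $PO_n$ with $n\ne1,2,4$. If $W$ has an irreducible summand of degree at least $C$, then $F(W)^G$ is rational.*

Set $Z_h=F(M_h\oplus M_h)^{G_h}$, with $G_h$ of the same type as $G$. We prove in 2.1 that $Z_h$ is rational for $h\le8$. Parts a), b) and c) then follow from 1.2, 6.1 and 4.1. Those three results hold for every $h$, so we also have:

**Corollary.** *Fix any $h$ and the type of $G$. Then $F(V)^G$ is rational over $Z_h$, as are the fields in 4.1 and 6.1. Two of these fields are isomorphic if they have the same transcendence degree. If $Z_h$ is stably rational, all those of large transcendence degree are rational.*

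We do not decide whether $Z_h$ is stably rational for $h\ge16$, or whether the four fields in $(*)$ are rational. The constants $n_0$ and $C$ are not computed.

The method of covariants used below is due to Shepherd-Barron [SB]. In [BGK] it is formulated for groups whose torsors are trivial. The torsors here are nontrivial and anisotropic, and much of our work consists in finding the required linear subspaces in twisted forms. Levels of stable rationality are studied in [BBG].

We now fix notation. Write $K\{t\}$ for a purely transcendental extension of $K$ of degree $t$. "Rational over $Z$" means $F$-isomorphic to some $Z\{t\}$. Following [S], a representation $W$ of a smooth linear algebraic group $H$ is **good** if its generic stabilizer (as a group scheme) is trivial. It then has a generic $H$ torsor $\mathcal P$ over $F(W)^H$. We write ${}^{\mathcal P}Y$ for the twist of an $H$ variety $Y$ by a torsor $\mathcal P$. The following standard fact contains the no-name lemma (see [CS]).

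**Proposition 0.1.** *Let $W$ be good, with generic torsor $\mathcal P$ over $K=F(W)^H$. For a geometrically integral quasi-projective $H$ variety $Y$, we have $F(W\times Y)^H=K({}^{\mathcal P}Y)$. If $Y$ is a representation, this field is $K\{\dim Y\}$.*

Say that $H$ has **level** $\le t$ over $Z$ if $F(W)^H\{t\}$ is rational over $Z$ for every good $W$.

Let $H'\subset H$ and let $Y$ be an $H$ variety. A representation $R$ of $H'$ is a **slice** of $Y$ if there is an equivariant rational map $Y\dashrightarrow H/H'$ whose fiber over the base point is a nonempty open subset of $R$. Then $Y$ is birational to $H\times^{H'}R$.

**Lemma 0.2.** *a) If $R$ is good for $H$ and $F(R)^H$ is rational over $Z$, then $H$ has level $\le\dim R$ over $Z$.*

*b) Suppose all twists of the $H$ variety $Y$ are rational, and $Y$ has a slice $R$ for $H'$. If $H'$ has level $\le t$ over $Z$ and $t\ge\dim R$, then $H$ has level $\le t+\dim H/H'$ over $Z$.*

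*Proof.* For a), apply 0.1 to $W\oplus R$ in both ways. For b), use
$$F(W)^H\{\dim Y\}\cong F(W\times Y)^H\cong F(W\oplus R)^{H'}\cong F(W)^{H'}\{\dim R\}$$
and adjoin $t-\dim R$ more variables. ∎

## Section One: Removing the odd part

Write $E=E_1\perp\dots\perp E_m$ with $\dim E_i=h$, and set $B=(\tilde G_h)^m/\mu_2\subset G$.

**Lemma 1.1.** *Every twist of $G/B$ is rational, of dimension $n(n-h)/2$.*

*Proof.* A $G$ torsor is a central simple algebra $A$ of degree $n$ with involution. The index of $A$ is a power of 2, so $A=M_m(D)$ with $D$ central simple of degree $h$.

The twist of $G/B$ parametrizes decompositions $1=e_1+\dots+e_m$ into orthogonal symmetric idempotents of rank $h$. Map such a decomposition to the flag $e_1A\subset(e_1+e_2)A\subset\cdots$. By Gram–Schmidt over the algebraic closure, this is an open immersion into the variety of flags of that type. The latter has a dense open subset isomorphic to the affine space of unitriangular matrices over $D$. ∎

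For $n\ge3$ the representation $M_n$ is good, because the symmetric and skew parts of a general matrix generate $M_n$. To see this, take one part diagonal with distinct eigenvalues: the symmetric part for $PO_n$, and the skew part for $PSp_n$. Take the other with all entries nonzero outside the diagonal, respectively outside the $2\times2$ diagonal blocks.

**Proposition 1.2.** *The field $F(V)^G$ is rational over $Z_h$. Over $Z_h$, the group $B$ has level $\le(m+1)h^2$ and $G$ has level $\le2n^2$.*

*Proof.* Consider the representation
$$R=\operatorname{End}(E_1)^2\oplus\bigoplus_{i\ge2}\operatorname{Hom}(E_1,E_i)$$
of $B$. It is good, since two general matrices generate $\operatorname{End}(E_1)$ and general maps $E_1\to E_i$ are invertible.

Let $\Phi$ be the space of bilinear forms on $E_1$ with the given symmetry. Modulo the isometry group of $E_i$, an isomorphism $E_1\to E_i$ is a nondegenerate element of $\Phi$. Hence
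$$F(R)^B=F(\operatorname{End}(E_1)^2\oplus\Phi^{m-1})^{G_h},$$
which is rational over $Z_h$ by 0.1. By 0.2 a), $B$ has level $\le(m+1)h^2$. This proves everything if $m=1$.

If $m\ge3$, then 1.1 and 0.2 b) bound the level of $G$ by
$$(m+1)h^2+n(n-h)/2=h^2(m^2+m+2)/2\le n^2 .$$
Finally, $F(V)^G=F(M_n)^G\{n^2\}$. ∎

## Section Two: Four and eight

**Theorem 2.1.** *$Z_h$ is rational over $F$ for $h\le8$.*

The case $h=1$ is trivial and $h=2$ is [S, 4.1]. For even $n$, the field $F(V)^{PO_n}$ is rational over $F(V)^{PSp_n}$ by Berele and Saltman [BS] (see [ST, Theorem 1] and the remarks after it). So it suffices to show that $PSp_h$ has level $\le h^2$ over $F$ for $h=4,8$.

The group $PSp_4$ is $SO_5$ of a quadratic form [KMRT, §15]. The proof of 1.1 applies to the stabilizer $\mu_2^4$ of an orthogonal decomposition into lines. That group has level $\le4$, so $PSp_4$ has level $\le14$.

For the rest of the section $G=PSp_8$. We follow the path of Rowen's theorem on triquadratic subfields [R]. The idea of finding square-central elements with a cubic form is taken from [BGT]. What we need in addition is that each step be a rational fibration.

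Let $\Gamma=\{0,1,2,3\}$ be the Klein four group, with $1+2=3$. Write $E=\perp_{i\in\Gamma}P_i$ with $P_i=F^2$. A symmetric element is a block matrix $(y_{ij})$ with $y_{ji}=\bar y_{ij}$, where the bar is the adjugate.

Let $J_0$ be the space of symmetric elements of trace zero, and put $\mathrm t=\frac12\operatorname{tr}$. Each $x\in J_0$ has four eigenvalues, each repeated twice. Let $f(x)$ be their third elementary symmetric function, and set $x^\#=x^2-\frac14\mathrm t(x^2)$. For $x,y\in J_0$,
$$x^{\#\#}=f(x)x,\qquad df_x(y)=\mathrm t(x^\#y).\tag1$$
The first identity can be checked on block scalar matrices, whose conjugates are dense. The second follows from the universal identity $3f(x)=\mathrm t(x^3)$.

**Lemma 2.2.** *Every twist of the cone $Y=\{f=0\}\subset J_0$ is rational.*

*Proof.* The cubic $f$ is geometrically irreducible. Otherwise it would have a linear factor, necessarily $G$ invariant, and $J_0$ has no invariant linear form.

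Consider a twist over $K$, given by an algebra $A$. By Merkurjev's theorem [M], $A$ is split by a tower of quadratic extensions, and $f$ then has a nontrivial zero. A cubic form with a nontrivial zero over a quadratic extension has one over the ground field. So $f(x)=0$ for some nonzero $x$ over $K$.

By (1), either $x$ or $x^\#$ is a nonzero element $x_0$ with $x_0^\#=0$, and then $f(x_0)=0$. Therefore
$$f(y+sx_0)=f(y)+s\,\mathrm t(y^\#x_0).$$
The coefficient of $s$ is not identically zero, as one sees by substituting $y^\#$ for $y$. Projection from $x_0$ is thus birational onto an affine space. ∎

Let $Y_a$ be the space of symmetric $y$ with $y_{ij}=0$ unless $i+j=a$. We use three subgroups $H_1\supset H_2\supset H_3$ of $G$.

- $H_1$ stabilizes the unordered pair $\{P_0+P_2,\ P_1+P_3\}$.
- $H_2=(SL_2^4\rtimes\Gamma)/\mu_2$, where $\Gamma$ translates the indices.
- $H_3$ is generated by $\Gamma$, the diagonal torus $T$, and the element $\iota$ with all diagonal blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

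The groups $G,H_1,H_2,H_3$ have dimensions $36,20,12,4$.

**Lemma 2.3.** *a) The $G$ variety $Y$ has a slice of dimension 10 for $H_1$.*

*b) The $H_1$ module $Y_1\oplus Y_3$ has the slice $Y_1$ for $H_2$.*

*c) The $H_2$ module $Y_1\oplus Y_2$ has a slice for $H_3$, consisting of the elements whose blocks are diagonal.*

*Proof.* a) For general $x\in Y$, the square of $x^\#$ is a nonzero scalar. Its two eigenspaces give a point of $G/H_1$. Over the base point, $x=(a+x',-a+x'')$, where $a$ is a scalar and $x',x''$ are traceless symmetric matrices of size 4. Such matrices have scalar squares. So $x^2$ is scalar on each half exactly when $ax'=ax''=0$. Since $x^\#$ is invertible, this forces $a=0$.

b) An element $y$ interchanges the two halves. For general $y$, the matrix $y^2$ has two eigenspaces, each meeting each half in a nondegenerate plane. This gives a point of $H_1/H_2$. Over the base point $y$ preserves $P_0+P_1$ and $P_2+P_3$, which says $y\in Y_1$.

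c) For general $y$, the matrix $g=y_{01}y_{13}y_{32}y_{20}$ has two eigenlines. Transporting them around the cycle gives the only two systems of lines $\ell_i\subset P_i$ preserved by the blocks of $y$. Their unordered pair is a point of $H_2/H_3$, and the fiber is as stated. ∎

**Lemma 2.4.** *$H_3$ has level $\le12$ over $F$.*

*Proof.* Let $R\subset Y_1\oplus Y_2\oplus Y_3$ consist of the elements whose blocks in $Y_1,Y_2$ are diagonal and whose blocks in $Y_3$ are antidiagonal. It has dimension 12. Put $p_{ij}=\det y_{ij}$ and
$$\Pi_1=p_{01}p_{23},\qquad\Pi_2=p_{02}p_{13},\qquad\Pi_3=p_{03}p_{12}.$$
The matrices $g=y_{01}y_{13}y_{32}y_{20}$ and $g'=y_{01}y_{12}y_{23}y_{30}$ are diagonal, say with entries $\mu,\bar\mu$ and $\mu',\bar\mu'$.

The weights of the blocks $01,23,02,03$ are, up to sign, $\epsilon_0-\epsilon_1$, $\epsilon_2-\epsilon_3$, $\epsilon_0-\epsilon_2$, $\epsilon_0+\epsilon_3$. They form a basis of the character group of $T$. Hence $R$ is good for $T$, and $F(R)^T=F(p_{ij},\mu,\mu')$.

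The traces $s=\mu+\bar\mu$ and $s'=\mu'+\bar\mu'$ are $H_3$ invariant. So $H_3$ permutes each of the pairs of monomials $\{\mu,\bar\mu\}$ and $\{\mu',\bar\mu'\}$. Both $\mu$ and $\mu'$ involve the same two coordinates of $Y_1$, namely $(y_{01})_{11}$ and $(y_{32})_{11}=(y_{23})_{22}$. The two permutations therefore agree.

Put $\delta=\mu-\bar\mu$. Then $w=(\mu'-\bar\mu')/\delta$ and $z=s'+ws$ are $H_3$ invariant. From
$$s^2-\delta^2=4\Pi_1\Pi_2,\qquad s'^2-w^2\delta^2=4\Pi_1\Pi_3$$
we get
$$(s'-ws)\,z=4\Pi_1(\Pi_3-w^2\Pi_2).$$
Thus $s$, $s'$ and $\delta^2$ lie in $L=F(p_{ij},w,z)$, and $F(R)^T=L(\delta)$. The eight generators of $L$ are algebraically independent, by transcendence degree.

The element $\iota$ fixes $L$ and negates $\delta$, while $\Gamma$ permutes the six $p_{ij}$ faithfully. So $R$ is good for $H_3$ and $F(R)^{H_3}=L^\Gamma$. This field is rational, because the linear action of $\Gamma$ can be diagonalized over $F$. Apply 0.2 a). ∎

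By 0.2 b), the groups $H_2$, $H_1$, $G$ have levels at most $20$, $28$, $44$. Since $44\le64$, Theorem 2.1 is proved.

## Section Three: Quadratic covariants

From now on $F$ is algebraically closed of characteristic 0, and $\mathfrak g=\operatorname{Lie}G$ is simple. Thus we exclude $PO_1$, $PO_2$ and $PO_4$. For a quadratic map $q$, put $b(x,y)=q(x+y)-q(x)-q(y)$. A subspace is **isotropic** if $q$ vanishes on it.

**Proposition 3.1.** *Let $W$ be irreducible. Let $U$ be a good representation of dimension $u$, irreducible under $G^0$, with generic torsor $\mathcal P$ over $K=F(U)^G$. Let $q:W\to U$ be a nonzero equivariant quadratic map. Suppose ${}^{\mathcal P}W$ has an isotropic subspace of dimension $2u^3$. Then $W$ is good, and $F(W)^G$ is rational over $K$.*

*Proof.* Write $W',U'$ for the twists, and $\Lambda_0$ for the given subspace. The radical of $b$ is zero, since $W$ is irreducible.

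Let $\xi$ be a nonzero linear form on $U'$. The $K$ points of the twist of $G^0$ are Zariski dense. So there are $K$ points $g_1,\dots,g_u$ of it such that the $\xi\circ g_i$ form a basis of $U'^*$. The pairings $\xi\circ g_i\circ b$ on $W'\times\Lambda_0$ have no common kernel in $\Lambda_0$, so one of them has rank $\ge2u^2$. For that $i$, the subspace $\Lambda_\xi=g_i\Lambda_0$ is isotropic, and $\xi\circ b$ has rank $\ge2u^2$ on $W'\times\Lambda_\xi$.

We construct $w$ and $v_1,\dots,v_j$ such that the $v_i$ span an isotropic subspace and the $b(w,v_i)$ are independent. Suppose this is done for some $j<u$. Choose $\xi\ne0$ killing all the $b(w,v_i)$. The space
$$Y=\{y:b(y,v_i)=0\text{ for all }i\}$$
has codimension $\le uj<u^2$. Hence $\xi\circ b$ is nonzero on $Y\times(Y\cap\Lambda_\xi)$, say at $(y,v_{j+1})$. Replacing $w$ by $w+y$ if necessary, we have $\xi(b(w,v_{j+1}))\ne0$, and the earlier $b(w,v_i)$ are unchanged.

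We end with an isotropic $\Lambda$ such that $b(w,\cdot):\Lambda\to U'$ is bijective for general $w$. Let $u_0\in U'$ be the tautological point and put $X=q^{-1}(u_0)$. For $v\in\Lambda$ we have $q(w+v)=q(w)+b(w,v)$. So $X\to W'/\Lambda$ is an isomorphism over a nonempty open subset.

In particular $q$ is dominant, so $W$ is good. Moreover $X=(W\times_U\mathcal P)/G$ is integral with function field $F(W)^G$. ∎

We next supply good representations. Let $e_\theta$ be a highest root vector, and $\rho(U)$ its rank on $U$.

**Lemma 3.2.** *a) If $\rho(U)>2\dim G$, then $U$ is good.*

*b) If $U$ is nontrivial and irreducible under $G^0$, then $\rho(U)\ge\dim U/\dim G$.*

*c) For a fixed $\lambda$ of even degree $d\ge4$, the module $[\lambda]$ is good for large $n$.*

*Proof.* The only closed orbit in $\mathbb P(\mathfrak g)$ is that of $e_\theta$. So every nonzero element of $\mathfrak g$ has rank $\ge\rho(U)$.

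If $g\ne1$, choose $X\in\mathfrak g$ with $gXg^{-1}\ne X$. From $gX-Xg=(g-1)X-X(g-1)$ we see that $g-1$ has rank $\ge\rho(U)/2$. Under the hypothesis of a), the pairs $(g,x)$ with $g\ne1$ and $gx=x$ thus form a variety of dimension less than $\dim U$. This proves a).

For b), choose a basis of $\mathfrak g$ consisting of conjugates of $e_\theta$. These have no common kernel on $U$.

For c), the vectors of weight $\epsilon_1+\epsilon_{i_2}+\dots+\epsilon_{i_d}$, with $3\le i_2<\dots<i_d$, lie in the image of $e_\theta$. So $\rho\ge\binom{\lfloor n/2\rfloor-2}{d-1}$, and a) applies. ∎

The covariants come from the enveloping algebra. Every irreducible $W$ has a nondegenerate invariant symmetric form $\langle\ ,\ \rangle$. The space $S^{2j}\mathfrak g$ is spanned by the powers $X^{2j}$, so it acts on $W$, via symmetrization, by self-adjoint operators. For a submodule $U^*\subset S^{2j}\mathfrak g$, the formula
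$$q(w)(\xi)=\langle w,\xi w\rangle\tag2$$
defines an equivariant quadratic map $W\to U$. It is nonzero exactly when some element of $U^*$ acts as a nonzero operator.

## Section Four: Large degree

**Theorem 4.1.** *For each $h$ there is a constant $C(h)$ with the following property, for all odd $m$. If $W$ has an irreducible summand of degree $\ge C(h)$, then $F(W)^G$ is rational over $Z_h$.*

*Proof.* It suffices to verify the hypotheses of 3.1 for irreducible $W$, of type $\lambda$ say. Indeed $u\ge n$, so $\dim W-u\ge2u^3-u\ge2n^2$, and the level bound in 1.2 applies. Further summands are covered by 0.1.

*A fixed value of $n$.* Let $U^*\subset S^{2j}\mathfrak g$ be the span of the conjugates of $e_\theta^{2j}$. It is irreducible under $G^0$, and by 3.2 we may fix $j$ so that $U$ is good. The map (2) is nonzero once $\lambda_1\ge2j$.

The field $K$ has transcendence degree at most $u$. By the Lang–Nagata theorem [P, Ch. 5], any $u$ quadratic forms over $K$ in more than $u2^u$ variables have a common nontrivial zero. An isotropic subspace of dimension $i$ can therefore be enlarged as long as $\dim W-(u+1)i>u2^u$. This handles all but finitely many $\lambda$.

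So we may assume that $m$ is large in terms of $h$. We make two preparations.

*Reduction of the torsor.* Let $H\subset B$ be the subgroup of monomial matrices. Every $G$ torsor reduces to $B$ by 1.1. Each block of the corresponding algebra contains an element with distinct eigenvalues which is symmetric in the orthogonal case, and skew in the symplectic case. Their eigenlines give a reduction to $H$. It therefore suffices to find an $H$ stable isotropic subspace of $W$ of dimension $\ge2u^3$.

*Branching.* Put $m'=(m-1)/2$ and $E'=E_1+\dots+E_{m'}$. Suppose $\mu\subset\lambda$ has fewer than $\frac12\dim E'$ rows. Then $[\mu]$ occurs in the restriction of $W$ to $Sp(E')$, respectively $SO(E')$.

To see this, use the classical branching rules [GW, §8.1]. They require one interlacing step for each dimension removed. The partitions $\nu^{(s)}_i=\max(\mu_i,\lambda_{i+s})$ interlace and have admissible lengths. They run from $\lambda$ to $\mu$ within the available $n-\dim E'\ge n/2$ steps.

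If $|\lambda|$ is large, one of the following two cases holds.

*Case 1: $\lambda_1\ge68$, or $G$ is symplectic and $\lambda$ has at least 34 rows.*

Let $\beta=\epsilon_1+\epsilon_2$. Since $\lambda_1+\lambda_2\ge2$, the element $e_\beta^2$ acts as a nonzero operator. The weight $2\beta$ occurs in $S^2\mathfrak g$ only in the summand $[2,2]$ and, in the symplectic case, in $[4]$. So one of these gives a nonzero map (2). It is good by 3.2 c), and $u\le n^4$.

Let $\omega_i\in E_i\otimes E_i$ be the tensor dual to the form. For $1\le j\le m'/2$ put $\eta_j=\omega_{2j-1}-\omega_{2j}$. The products of 17 distinct $\eta_j$ are traceless and independent. They lie in $[34]$ in the orthogonal case, and in $[1^{34}]$ in the symplectic case. For symplectic $G$ with $\lambda_1\ge68$, use instead $\eta_j=\sum(xy)^2\in S^4E_j$, summed over the standard hyperbolic pairs $x,y$ of $E_j$. The products then lie in $[68]=S^{68}E'$.

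All these tensors are fixed by the block monomial isometries of $E'$. Now restrict $W$ to the product of the isometry groups of $E'$ and $E'^\perp$. By the branching statement it has a summand $[\mu]\otimes W''$, up to a determinant twist, where $[\mu]$ is the module just used. Hence $W$ contains $\sigma\otimes M$, where $\sigma$ is an irreducible $H$ module, $H$ acts trivially on $M$, and
$$\dim M\ge\binom{\lfloor m'/2\rfloor}{17}\ge4u^4 .$$

On $\sigma\otimes M$, the map $b$ is given by a bilinear map
$$\gamma:M\times M\to\operatorname{Hom}_H(\sigma\otimes\sigma,U).$$
The target has dimension at most $u$, since $\sigma$ occurs at most $u$ times in $\sigma^*\otimes U$.

Suppose $\gamma$ vanishes on a subspace $M'$ of dimension $i<2u^3$. The $x$ with $\gamma(x,M')=0$ also satisfy $\gamma(M',x)=0$, because $b$ is symmetric. Modulo $M'$ they form a space of dimension at least $\dim M-(u+1)i>u$. As $F$ is algebraically closed, some $x\notin M'$ among them has $\gamma(x,x)=0$. So $M'$ can be enlarged to dimension $2u^3$, and $\sigma\otimes M'$ is the required subspace.

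*Case 2: $G$ is orthogonal and $\lambda$ has at least $d'=h(12h+7)$ rows.*

Take $U^*=\bigwedge^{4h}E\subset S^{2h}\mathfrak g$, spanned by the principal Pfaffians of size $4h$. It is good and irreducible under $G^0$ for large $n$, and $u\le n^{4h}$.

The Pfaffian of $\mathfrak{so}_{4h}$ gives a nonzero central element of degree $2h$ in its enveloping algebra, which changes sign under reflections. By the Harish-Chandra isomorphism, it acts on a highest weight vector of $W$ by a nonzero multiple of $\prod_{i=1}^{2h}(\lambda_i+2h-i)$. Thus (2) is nonzero.

Decompose $W=\bigoplus W_S$ under the diagonal group $\{\pm1\}^n$, with characters indexed by subsets $S$ of the coordinates. The dimension of $W_S$ depends only on $|S|$. Also $b(W_S,W_{S'})=0$ unless $|S\triangle S'|=4h$.

Branching with $\mu=(1^{d'})$ gives an $S$ with $W_S\ne0$ and $d'\le|S|\le n-d'$. Write $|S|=s_0+ht$ with $0\le s_0<h$. Then $t$ and $m-1-t$ are both at least $12h+6$.

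Choose greedily a family $\mathcal T$ of $t$-subsets of $\{2,\dots,m\}$ whose pairwise symmetric differences have size at least 6. Each choice excludes at most $m^4$ subsets, so
$$|\mathcal T|\ge m^{-4}\binom{m-1}{12h+6}\ge2u^3 .$$
Consider all sets $S$ made of $s_0$ coordinates from the first block, together with the blocks indexed by a member of $\mathcal T$. Two of them have symmetric difference of size $\le h$ or $\ge6h$. The sum of these $W_S$ is therefore isotropic. It is $H$ stable and has dimension at least $|\mathcal T|$. ∎

## Section Five: Small degree

In this section $G=PSp_n$ and $n=2r$. We fix $\lambda$ of degree $d=2k\ge4$, put $W=[\lambda]$, and take $r$ large in terms of $\lambda$.

Write $E=P_1\perp\dots\perp P_r$ as a sum of planes, and now let $\omega_i\in P_i\otimes P_i$ be dual to the form. Put $N=(SL_2^r\rtimes S_r)/\mu_2$. The center $\{\pm1\}^r$ of $SL_2^r$ gives a decomposition $W=\bigoplus W_S$ over subsets $S\subset\{1,\dots,r\}$. Let $W^{(j)}$ be the sum of the $W_S$ with $|S|=j$.

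The space $J$ of self-adjoint endomorphisms of $E$ is $\Delta\oplus\mathcal O$. Here $\Delta$ consists of the block scalars, and $\mathcal O=\bigoplus_a\mathcal O_a$ has a 4-dimensional summand for each pair $a=\{i,j\}$. Taking eigenspaces shows that $\Delta$ is a slice of $J$ for $N$. Since $J$ is a summand of $V$, the field $F(V)^G$ is the invariant field of a good representation of $N$ of dimension $\le2n^2$. By 1.2 and 0.2 a):

**Lemma 5.1.** *$N$ has level $\le2n^2$ over $Z_h$.*

We need an explicit model of $W$. In the irreducible $\mathbb Q[S_d]$ module of type $\lambda$, choose a common eigenvector of $(12),(34),\dots,(d-1\ d)$, with eigenvalues $\tau_1,\dots,\tau_k$. Let $\pi\in\mathbb Q[S_d]$ act as the orthogonal projection on this vector, and as zero on the other irreducible modules. Then $W$ is the space of traceless tensors in $\pi E^{\otimes d}$ [GW, §10.2].

Suppose $\theta_s,\theta'_s$ are 2-tensors of symmetry $\tau_s$, and that different values of $s$ involve disjoint sets of planes. Then
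$$\langle\pi(\theta'_1\otimes\dots\otimes\theta'_k),\ \pi(\theta_1\otimes\dots\otimes\theta_k)\rangle=\kappa\prod_s\langle\theta'_s,\theta_s\rangle,\tag3$$
where $\kappa\ne0$ depends only on $\lambda$. Indeed $\pi$ is a self-adjoint idempotent, and only permutations preserving each pair of positions contribute. If the $\theta_s$ are traceless, then $\pi(\theta_1\otimes\dots\otimes\theta_k)\in W$.

Let $\xi\in J$ act on tensors as a derivation. For $0\ne\xi\in\mathcal O$, let $I$ be the graph whose edges are the pairs $a$ with $\xi_a\ne0$. Let $\operatorname{rk}\xi$ be the rank of the pairing $\langle y,\xi v\rangle$ on $W^{(2)}\times W^{(0)}$. For $y\in W_a$ this pairing equals $\langle y,\xi_av\rangle$.

**Lemma 5.2.** *a) $\operatorname{rk}\xi\ge\lceil|I|/10r\rceil\,\lfloor r/4k\rfloor^{k-1}$.*

*b) If $\lambda\ne(1^4)$, then $\operatorname{rk}\xi\ge4|I|$.*

*Proof.* a) A maximal matching in $I$ has at least $|I|/2r$ edges. Choose a matching with $\lceil|I|/10r\rceil$ edges, and an index $l$ outside it.

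For an edge $a=\{i,j\}$ of the matching, define $\theta_a$ as follows. If $\tau_1=-1$, take $\omega_i-\omega_l$. If $\tau_1=1$, take $p\otimes p$ with $p\in P_i$ and $\xi_ap\ne0$. In both cases $\xi_a\theta_a\ne0$. Choose $\theta'_a\in P_i\otimes P_j+P_j\otimes P_i$, of symmetry $\tau_1$, which pairs nontrivially with it.

At least $r/2$ indices remain. For each $s=2,\dots,k$, reserve $\lfloor r/4k\rfloor$ pairs of them, all disjoint. On each reserved pair $\{i',j'\}$ choose a nonisotropic tensor of symmetry $\tau_s$, either $\omega_{i'}-\omega_{j'}$ or an element of $S^2P_{i'}$. A choice $\beta$ of one reserved pair for each $s$ gives a product $\theta_\beta$. Put
$$v_{a,\beta}=\pi(\theta_a\otimes\theta_\beta)\in W^{(0)},\qquad y_{a,\beta}=\pi(\theta'_a\otimes\theta_\beta)\in W_a .$$
Comparing the planes involved shows that $\langle y_{a,\beta},\xi v_{a',\beta'}\rangle=0$ unless $(a,\beta)=(a',\beta')$. In that case it is nonzero by (3). This proves a).

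b) For $k\ge3$ this follows from a). Four partitions remain.

Suppose $\lambda$ is $(4)$, $(3,1)$ or $(2,2)$. We may take $\tau_1=\tau_2=1$. For $a=\{i,j\}$ put
$$\Lambda_a=\pi(S^2P_i\otimes S^2P_j)\subset W^{(0)},\qquad Q=P_i+P_j .$$
By (3), $\Lambda_a\cong S^2P_i\otimes S^2P_j$. The action $\mathcal O_a\otimes\Lambda_a\to\pi Q^{\otimes4}$ is nonzero, because commutators in $\mathcal O_a$ span $\mathfrak{sl}(P_i)\oplus\mathfrak{sl}(P_j)$. So it has a nonzero component in some $S^cP_i\otimes S^{c'}P_j$ with $c,c'\in\{1,3\}$.

For a highest weight vector of $\mathcal O_a\cong P_i\otimes P_j$, that component is a tensor product of two maps of rank $\ge2$. By semicontinuity, every nonzero $\xi_a$ has rank $\ge4$ on $\Lambda_a$.

This rank is detected by $W$. Indeed, let $\phi$ be an anti-isometry from $Q$ onto the sum of two other planes. For $t\in\pi Q^{\otimes4}$, the tensor $(1+\phi)^{\otimes4}t$ is traceless, since $(1+\phi)Q$ is totally isotropic. It pairs with $Q^{\otimes4}$ as $t$ does.

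Project these test tensors to $W_a$, and then to the invariants of all $SL(P_l)$ with $l\notin a$. Their pairing with $\xi_a\Lambda_a$ is unchanged. They are now orthogonal to $\xi_a\Lambda_{a'}$ for $a'\ne a$, since that space has no $SL(P_l)$ invariants for $l\in a'\setminus a$. So the ranks for the different edges add.

Finally let $\lambda=(2,1,1)$, and take $\tau_1=-1$, $\tau_2=1$. Choose a spanning forest of $I$, with $\varphi$ edges. Then $4|I|\le2\varphi(\varphi+1)\le2r\varphi$. If $\varphi\le3$, part a) suffices, so assume $\varphi\ge4$.

For each $l$, consider the vectors
$$v=\pi\Big(\sum_{i\ne l}c_i\omega_i\otimes\theta\Big),\qquad \sum c_i=0,\quad\theta\in S^2P_l .$$
Test them against $y=\pi(\theta'_a\otimes\theta')$, where $a=\{i,j\}$ is an edge of the forest avoiding $l$, $\theta'\in S^2P_l$, and $\theta'_a$ is alternating with $\langle\theta'_a,\xi_a\omega_i\rangle\ne0$. Self-adjointness gives $\xi_a\omega_i=\xi_a\omega_j$. So by (3) the pairing is a nonzero constant times $(c_i+c_j)\langle\theta',\theta\rangle$.

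The forms $c_i+c_j$ along a forest are independent, and the condition $\sum c_i=0$ lowers their rank by at most one. Different values of $l$ do not interact, by $SL(P_l)$ equivariance. Each edge avoids $r-2$ indices, so
$$\operatorname{rk}\xi\ge3(r-2)\varphi-3r\ge2r\varphi\ge4|I|$$
for $r\ge24$. ∎

**Lemma 5.3.** *$W^{(d)}$ is good for $N$, and $F(W^{(d)}\oplus W^{(2)})^N$ is rational over $Z_h$. This includes the case $\lambda=(1^4)$.*

*Proof.* For $|S|=d$, the space $W_S$ is a nonzero sum of copies of $\bigotimes_{i\in S}P_i$. Let $1\ne g\in N$.

If $g$ carries $P_i$ to $P_j$ with $j\ne i$, it moves every $W_S$ with $i\in S$ and $j\notin S$. Otherwise $g=(g_i)$, and some two of its components $g_i,g_j$ are not the same scalar. Then $g$ acts nontrivially on $W_{S'\cup\{i\}}$ or $W_{S'\cup\{j\}}$, for each $(d-1)$-set $S'$ avoiding $i$ and $j$.

In either case the fixed space of $g$ has codimension at least $\frac12\binom{r-2}{d-1}>3r=\dim N$. So $W^{(d)}$ is good.

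By 5.2 a), each $W_a$ has dimension at least $\lfloor r/4k\rfloor$. Hence $\dim W^{(2)}\ge2n^2$, and 5.1 applies. ∎

**Theorem 5.4.** *If $\lambda\ne(1^4)$, then $F(W)^G$ is rational over $Z_h$.*

*Proof.* Define $q:W\to J^*\cong J$ by formula (2). Let $q_{\mathcal O}$ and $b_{\mathcal O}$ be the $\mathcal O$ components of $q$ and $b$. Considering characters, $q_{\mathcal O}$ vanishes on $W^{(0)}$. Likewise the linear map
$$b_{\mathcal O}(w,\cdot):W^{(0)}\to\mathcal O$$
depends only on the component $y\in W^{(2)}$ of $w$.

This map fails to be onto exactly when $\langle y,\xi W^{(0)}\rangle=0$ for some nonzero $\xi\in\mathcal O$. Up to scalars, the $\xi$ with a given graph $I$ form a variety of dimension $4|I|-1$. By 5.2 b), each of them imposes at least $4|I|$ conditions on $y$. So the map is onto for $w$ in a dense open set $\Omega$.

It follows that $X=\{w\in\Omega:q_{\mathcal O}(w)=0\}$ is an $N$ equivariant affine bundle over a dense open subset of $W/W^{(0)}$. It is irreducible, of codimension $\dim\mathcal O$ in $W$.

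We claim that $q(X)$ meets the set $\Delta'\subset\Delta$ of elements with $r$ distinct eigenvalues. Let $J_0\subset J$ be the traceless part, an irreducible $G$ module. Its highest weight vector lies in $\mathcal O_{\{1,2\}}$. It pairs $W_{S'\cup\{1\}}$ nontrivially with $W_{S'\cup\{2\}}$, for each $(d-1)$-set $S'$ avoiding 1 and 2. By semicontinuity, the form $\langle w,\xi w'\rangle$ has rank $\ge\binom{r-2}{d-1}$ for every nonzero $\xi\in J_0$.

The locus where the component $W\to J_0$ of $q$ is not smooth therefore has codimension at least $\binom{r-2}{d-1}-\dim J_0$. This exceeds $\dim\mathcal O$, so that component is smooth at some point of $X$. Near such a point $X\to\Delta\cap J_0$ is open, which proves the claim.

Now $G\times^Nq^{-1}(\Delta')$ is a nonempty open subset of $W$. Hence $N$ permutes the components of $q^{-1}(\Delta')$ transitively. The subset $X\cap q^{-1}(\Delta')$ is nonempty, open and $N$ stable, so it is dense. Thus $F(W)^G=F(X)^N$.

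The module $W/W^{(0)}$ contains $W^{(d)}\oplus W^{(2)}$ as a summand, and twists of affine spaces are affine spaces. By 0.1 and 5.3, $F(X)^N$ is rational over $Z_h$. ∎

## Section Six: Finishing the proof

**Theorem 6.1.** *Let $G=PSp_n$, with $m$ large in terms of $h$. Let $W$ be a representation whose nontrivial part is not $0$, $[2]$, $[1,1]$ or one of the four modules $(*)$. Then $F(W)^G$ is rational over $Z_h$.*

*Proof.* There are only finitely many partitions with $4\le|\lambda|<C(h)$. For large $m$, both 5.4 and 3.2 c) apply to all of them at once. By these results, 4.1 and 0.1, we may assume that $W$ is a sum of copies of $[1^4]$, $[2]$ and $[1,1]$. Of these, $[1,1]=J_0$ has the smallest dimension.

Suppose $[1^4]$ is a summand. It is good, and there is another summand. So $F(W)^G$ is rational over
$$F([1^4]\oplus J_0)^G=F\big([1^4]\oplus(\Delta\cap J_0)\big)^N .$$
This field is rational over $Z_h$ by 5.3.

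Otherwise $W$ has at least three summands of degree 2. Let $W_1$ be the sum of two of them. We check that $W_1$ is good.

- If one summand is $[2]$, its generic stabilizer is the maximal torus. The short roots are weights of the other summand, and they generate the root lattice.
- If both are $[1,1]$, the first has generic stabilizer $SL_2^r/\mu_2$. For a general element $y$ of the second, $y_{12}y_{23}y_{31}$ and $y_{12}y_{24}y_{41}$ generate $M_2$, and the blocks $y_{1j}$, $j\ne1$, are invertible. So its stabilizer in this group is trivial.

The remaining summands have dimension at least $\binom n2-1\ge\dim G/B$. By 0.1 and 1.1, $F(W)^G$ is rational over $F(W_1\times G/B)^G=F(W_1)^B$.

As a $B$ module, $W_1$ contains $\bigoplus_{i<j}\operatorname{Hom}(E_i,E_j)^2$. The terms with $i=1$ form a good representation, again because two general matrices generate $\operatorname{End}(E_1)$. The other terms have dimension $h^2(m-1)(m-2)$, which is at least $(m+1)h^2$ for $m\ge5$. The level bound for $B$ in 1.2 completes the proof. ∎

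It remains to account for the modules omitted in 6.1. For $0$, $[2]$ and $[1,1]$, the invariant field is trivial or is that of a finite reflection group acting on a diagonal slice, so it is rational. The four modules $(*)$ are good, by 3.2 c) and the proof above. Their invariant fields are thus stably isomorphic to $Z_h$.

Taking $h\le8$ and applying 2.1 proves the Theorem.
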